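\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bfe}{\mathbf e}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ti}{\widetilde}
\newcommand{\bd}{\bar\delta}
\newcommand{\err}{\mathrm{err}}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
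\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Generic regularity for the harmonic map heat flow]{Global regularity for the harmonic map heat flow\\ with generic boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the harmonic map heat flow from a bounded planar domain into $\Sp^n$, $n\ge3$, or into a compact simple Lie group. Solutions can blow up in finite time. We prove that for every smooth initial map, and for a residual set of smooth time-dependent Dirichlet data, the solution stays smooth for all time. There is no assumption on symmetry, on the size of the energy, or on the bubble tree. The proof rests on a decay estimate for the tension near an arbitrary interior singular point, and on a Carleman estimate showing that an exponentially small change of the boundary values excites the instability of the smallest bubbles.
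\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}

Let $\Omega\subset\R^2$ be a bounded domain with smooth boundary. We give the orthogonal group $O(k)\subset\R^{k\times k}$ the metric induced by $\ang{X,Y}=\tr(X^TY)$, and we take as target a closed, totally geodesic submanifold $N\subset O(k)$. The harmonic map heat flow into $N$ is the gradient flow of
\[
E(u):=\int_\Omega \bfe(u)\,dx,\qquad \bfe(u):=\tfrac12|\na u|^2 .
\]
Its Cauchy--Dirichlet problem reads
\begin{equation}\label{eq:hf}
\begin{gathered}
\p_tu=\cT(u):=\Delta u+\cN(u),\qquad \cN(u):=-\p_iu\,u^{-1}\p_iu,\\
u(0)=u_0,\qquad u|_{\p\Omega}=g .
\end{gathered}
\end{equation}
The tension $\cT(u)$ is tangent to $N$, while $\cN(u)$ is normal to $O(k)$ and $|\cN(u)|\le|\na u|^2$. With $A:=u^{-1}\na u$, the equation is $u^{-1}\p_tu=\dv A$.

We fix $u_0\in C^\infty(\overline\Omega,N)$ and let the boundary values range over
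\[
\cG:=\{g\in C^\infty([0,\infty)\times\p\Omega,N): g(0)=u_0|_{\p\Omega}\}.
\]
With the topology of smooth convergence on compact sets, $\cG$ is completely metrizable. We write $T_+(g)\in(0,\infty]$ for the first singular time of \eqref{eq:hf}.

Singularities are caused by the concentration of harmonic two-spheres. We consider targets with the following property.
\begin{itemize}
\item[(U)] Every non-constant harmonic map $\Sp^2\to N$ is unstable, that is, the second variation of the energy is negative in some direction.
\end{itemize}
The main example is the round sphere $\Sp^n$ with $n\ge3$. If $\gamma_0,\dots,\gamma_n$ are anticommuting symmetric matrices in $O(k)$, then $x\mapsto\sum x_i\gamma_i$ is a totally geodesic homothetic embedding of $\Sp^n$. Under it, \eqref{eq:hf} is the usual equation $\p_tu=\Delta u+|\na u|^2u$, and (U) is a theorem of Leung \cite{Leung}. Compact simple Lie groups and quaternionic projective spaces are further examples. Indeed, by Burstall, Rawnsley and Salamon \cite{BRS}, a compact, simply connected, irreducible symmetric space with $\pi_2=0$ carries no non-constant stable harmonic two-sphere.

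\subsection{Statement of the results}

Our main result says that for these targets blow-up is exceptional.

\begin{mainthm}[Generic regularity]\label{thm:main}
Let $N$ satisfy \emph{(U)}, for instance $N=\Sp^n$ with $n\ge3$, and let $u_0\in C^\infty(\overline\Omega,N)$ be arbitrary.

\emph{(Generic data)} For each $T_1<\infty$ the set $\{g: T_+(g)>T_1\}$ is open and dense in $\cG$. Hence, for $g$ in a dense $G_\delta$ subset of $\cG$, the solution to \eqref{eq:hf} is smooth on $(0,\infty)\times\overline\Omega$.

\emph{(Prevention of blow-up)} Let $g\in\cG$ and $0\le t_0<T_+(g)$. Every neighborhood of $g$ contains some $\ti g$ such that $\ti g=g$ for $t\le t_0$ and $T_+(\ti g)=\infty$.
\end{mainthm}

The proof needs a quantitative fact about arbitrary singularities, which does not use (U). Let $\eps_0$ be the constant in Lemma~\ref{lem:eps}; at least this much energy concentrates at every singular point $x_0$. Let $\lam_{x_0}(t)$ be the radius of the smallest ball centered at $x_0$ in which $u(t)$ has energy $\eps_0/2$.

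\begin{mainthm}[Decay of the tension]\label{thm:tension}
Let $u$ be an $O(k)$-valued solution to \eqref{eq:hf} with $T:=T_+<\infty$, and let $x_0\in\Omega$ be a singular point. Then, for $t_0<T$ close to $T$,
\[
\int_{t_0}^T\bigg(\int_{|x-x_0|<\sqrt{T-t}}|\p_tu|^2\,dx+\frac{\lam_{x_0}(t)^2}{(T-t)^2}\bigg)\frac{dt}{T-t}<\infty .
\]
\end{mainthm}

\begin{rem}
The theory of \eqref{eq:hf} goes back to Struwe \cite{Struwe85} and, in the presence of a boundary, to Chang \cite{Chang}. Chang, Ding and Ye \cite{CDY} found finite time blow-up for maps from the disk to $\Sp^2\subset\Sp^n$. Bubbling along a sequence of times is classical, see \cite{Qing}. Jendrej and Lawrie \cite{JL} proved that for equivariant maps into $\Sp^2$ the bubble decomposition holds continuously in time, and Jendrej, Lawrie and Schlag \cite{JLS} proved a version without symmetry. Much finer information is now available in equivariant classes \cite{KM,Kim,JK} and for isolated bubbles \cite{RWW}. These works describe a singularity that is assumed to form. Theorem~\ref{thm:main} concerns the question of whether a typical solution has one.
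\end{rem}

\begin{rem}
For $N=\Sp^2$, formal asymptotics and numerics led van den Berg and Williams \cite{vdBW} to predict that blow-up is not generic, although it is stable among corotational maps \cite{RS}. The solutions constructed by D\'avila, del Pino and Wei \cite{DDW} persist in codimension one. Xiang \cite{Xiang} recently asked whether boundary controls can prevent blow-up. He showed that they can for corotational data lying below explicit barriers, with a control whose size depends on the barrier. We know of no earlier result that removes an arbitrary singularity by an arbitrarily small change of the data. In elliptic problems, perturbing the boundary values is a standard route to generic regularity; see Hardt and Simon \cite{HS} for minimal hypersurfaces and Li \cite{Li} for harmonic maps.
\end{rem}

\begin{rem}
The closest predecessors of Theorem~\ref{thm:tension} treat almost-holomorphic flows into K\"ahler manifolds with nonnegative bisectional curvature. There Song and Waldron \cite{SW} bounded the concentration scale by $O(T-t)$. He, Li and Song \cite{HLS} improved this by a logarithm and proved that the tension converges in $L^2$. We assume neither a complex structure nor smallness. Some structure is necessary, since for general targets the concentration can be much slower \cite{Topping}.
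\end{rem}

\begin{rem}
Our perturbations depend on time, and the proof uses this in an essential way. We do not decide whether it suffices to perturb $u_0$ alone. The target $\Sp^2$, whose bubbles are stable, is not covered by Theorem~\ref{thm:main}. We make no claim about the behavior as $t\to\infty$.
\end{rem}

\subsection{Summary of the proof}

The following account is informal. Suppose that shortly before the blow-up time the smallest bubble has scale $\lam$ and lies at distance $d$ from $\p\Omega$. By (U), the linearized flow has a mode growing at a rate $\simeq\lam^{-2}$. We try to excite it from the boundary and let it grow to size one. The perturbed solution then dissipates a fixed amount of additional energy. This can happen only finitely many times on $[0,T_1]$, so finitely many perturbations remove all singularities. The counting is in the spirit of the work of Colding and Minicozzi \cite{CM} on mean curvature flow.

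There are two obstacles. First, \eqref{eq:hf} is a system, so the one-sided perturbations of \cite{HS,CCMS} are unavailable. Second, the bubbles may change shape or collide, so an unstable mode can only be followed for a short time. During a time $h$, a signal from the boundary reaches the bubble with amplitude at best $e^{-cd^2/h}$, while the instability gains a factor $e^{ch/\lam^2}$. We therefore need the bubbles to stay frozen for a time $h\gg d\lam$. They do stay frozen as long as $h\|\p_tu\|_{L^2}\ll\lam$, with the norm taken near the singular point. The two requirements are compatible if
\begin{equation}\label{eq:criterion}
d\,\|\p_tu\|_{L^2}\ll1 .
\end{equation}
The scale $\lam$, for which we have no lower bound, has dropped out.

At a boundary singularity $d\to0$, and \eqref{eq:criterion} follows from the energy inequality. At an interior singularity $d\simeq1$, and \eqref{eq:criterion} is supplied by Theorem~\ref{thm:tension}. We prove that theorem in Section~\ref{sec:tension}. In self-similar variables we combine the linear part of the solution with the second moment of the energy of the remainder, so that their interaction cancels. The energy of the bubbles is controlled by the almost quantization estimate of Lemma~\ref{lem:quant}, which requires no bubble decomposition.

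In Section~\ref{sec:frozen} we select the frozen intervals. We then show that an unstable solution of the adjoint equation is visible on $\p\Omega$ with amplitude at least $e^{-Cd/\lam}$. For this we use a Carleman weight with additional convexity at each bubble. Section~\ref{sec:conclusion} contains the nonlinear instability and the counting.

\subsection{Notational conventions}

We sum over repeated indices $i\in\{1,2\}$. We write $\ang x=(1+|x|^2)^{1/2}$, $\nu$ for the outer normal, and $E(u;B)=\int_{B\cap\Omega}\bfe(u)$. We fix a smooth radial cut-off $0\le\chi\le1$ with $\chi=1$ on $B_1$ and $\supp\chi\subset B_2$. The notation $X\lesssim Y$, or $X=O(Y)$, means $|X|\le CY$. Auxiliary letters introduced inside a proof, or inside Section~\ref{sec:tension}, are local to it.

\section{Preliminaries}

\subsection{Well-posedness}

By standard parabolic theory, for each $g\in\cG$ there is a unique maximal solution to \eqref{eq:hf} which lies in $W^{2,1}_p$ on compact time intervals for all $p<\infty$. It is smooth on $(0,T_+)\times\overline\Omega$, and it continues as long as $\na u$ is bounded. By continuous dependence, $T_+$ is lower semicontinuous on $\cG$. In the next two lemmas $T_1<\infty$ is fixed and all times are less than $\min(T_+,T_1)$.

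\begin{lem}[Small energy regularity]\label{lem:eps}
There are $\eps_0>0$ and $C_j$, depending only on $k$ and $j$, with the following property. Let $x\in\overline\Omega$, $r^2<t$, and
$\eps:=\sup_{t'\in[t-r^2,t]}E(u(t');B_r(x))\le\eps_0$.
If $r\le r_j(\Omega,g,T_1)$, then $|\na^ju(t)|\le C_jr^{-j}$ on $B_{r/2}(x)\cap\Omega$. The radius $r_j$ is locally uniform in $g$. If $B_r(x)\subset\Omega$, then $|\na u(t,x)|\lesssim\sqrt\eps/r$.
\end{lem}

\begin{proof}
For time-independent $g$ this is classical \cite{Struwe85,Chang}, and the usual argument applies in general. Suppose the gradient bound fails along a sequence with $r,\eps\to0$. Point selection gives rescaled solutions with $|\na u|\le2$ on a unit backward cylinder and $|\na u|=1$ at the center of its top. Their boundary values, if any, converge smoothly to a constant. The $C^{1,\alpha}$ estimate then bounds the energy from below, a contradiction. Schauder estimates give the higher derivatives.
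\end{proof}

\subsection{Basic estimates}

\begin{lem}[Energy inequalities]\label{lem:energy}
There is $\bar E$, depending only on $\Omega$, $E(u_0)$, $T_1$ and a bound for $\|g\|_{C^1([0,T_1]\times\p\Omega)}$, such that
\[
\sup_tE(u(t))+\int\big(\|\p_tu\|_{L^2(\Omega)}^2+\|\p_\nu u\|^2_{L^2(\p\Omega)}\big)\,dt\le\bar E .
\]
If $0\le\phi\le1$ is Lipschitz and $t<t'$, then, with $C$ depending on the same quantities,
\begin{equation}\label{eq:local}
\Big|\int\phi\,\big(\bfe(u(t'))-\bfe(u(t))\big)\Big|\le\int_t^{t'}\!\|\p_tu\|_{L^2}^2+C\sqrt{t'-t}+C\|\na\phi\|_\infty\int_t^{t'}\!\|\p_tu\|_{L^2(\supp\phi)} .
\end{equation}
If the absolute value is removed, the first term on the right can be dropped.
\end{lem}

\begin{proof}
We have
\[
\frac d{dt}\int\phi\,\bfe(u)=-\int\phi|\p_tu|^2-\int\ang{\p_tu,\na\phi\cdot\na u}+\int_{\p\Omega}\phi\ang{\p_\nu u,\p_tg}.
\]
Pairing \eqref{eq:hf} with $V\cdot\na u$, where $V$ is a vector field extending $\nu$, gives the Rellich inequality
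\[
\|\p_\nu u\|_{L^2(\p\Omega)}^2\lesssim\|g\|_{C^1}^2+E(u)+E(u)^{1/2}\|\p_tu\|_{L^2}.
\]
Taking $\phi=1$ and using Gronwall's inequality proves the first claim. The others follow from the identity above.
\end{proof}

Suppose that $T:=T_+<\infty$. By \eqref{eq:local} the measures $\bfe(u(t))\,dx$ converge as $t\to T$. By Lemma~\ref{lem:eps} their limit is
\[
\bfe(u(T))\,dx+\sum_{x\in S}\fm(x)\delta_x,\qquad \fm(x)\ge\eps_0 ,
\]
where the singular set $S\subset\overline\Omega$ is finite and non-empty, and $u$ is smooth up to time $T$ away from $S$. Set
\[
L(t):=\int_t^T\|\p_tu\|_{L^2(\Omega)}=o(\sqrt{T-t}).
\]
Letting $t'\to T$ in \eqref{eq:local} has two consequences. First,
\begin{equation}\label{eq:lam-L}
\lam_{x_0}(t)\lesssim L(t)\qquad\text{for $x_0\in S$ and $t$ close to $T$.}
\end{equation}
Second, if $t_n\to T$, $r_n\to0$ and $L(t_n)/r_n\to0$, then
\begin{equation}\label{eq:away}
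\sup\big\{E(u(t);B_{r_n}(x)):\ t_n\le t<T,\ \dist(x,S)\ge2r_n\big\}\to0 .
\end{equation}

\subsection{Almost quantization of the energy}

A harmonic map into a compact group defines a loop of flat connections, see Uhlenbeck \cite{Uhl}, and as a result harmonic spheres have quantized energy, see Valli \cite{Valli}. We need a version for maps with small tension.

\begin{lem}\label{lem:quant}
There is $\kappa_0>0$ with the following property. Let $v:\R^2\to O(k)$ be smooth and equal to a constant $c$ outside a compact set. Let $\tau:=\cT(v)$ and, in polar coordinates, $Y(r,\alpha):=\int_r^\infty|\na v(r',\alpha)|\,dr'$. If $\kappa:=\|\tau\|_{L^1}\le\kappa_0$, then
\[
\dist\Big(\frac12\int\ang{\cN(v),v-c},\,8\pi\Z\Big)\lesssim\int|\tau|\,Y\min(1,Y)+\kappa\int|\tau|\,Y+\kappa^3 .
\]
\end{lem}

We will combine this with Hardy's inequality $\|Y\|_{L^2}\le\||y|\na v\|_{L^2}$.

\begin{proof}
\textbf{Step 1: a loop of connections.} Let $A=v^{-1}dv$, $*A=A_1dy_2-A_2dy_1$, and
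\[
A^\vt:=\tfrac12(1-\cos\vt)A+\tfrac12\sin\vt\,{*A},\qquad\vt\in\R/2\pi\Z .
\]
Since $dA+A\wedge A=0$, the curvature of $A^\vt$ is $\frac12\sin\vt\,d{*A}$. Thus
\[
F:=\p_rA^\vt_\alpha-\p_\alpha A^\vt_r+[A^\vt_r,A^\vt_\alpha]=\tfrac12r\sin\vt\;v^{-1}\tau .
\]
Let $\iiint$ denote the integral over $r>0$, $\alpha$ and $\vt$ with respect to $dr\,d\alpha\,d\vt$, and let $\iint_0$ be the integral over the torus $r=0$. For a matrix-valued form $B$ put $\Sigma(B):=\iiint\tr(B_r\p_\vt B_\alpha-B_\alpha\p_\vt B_r)$. Then
\[
\Sigma(A^\vt)=\int_0^{2\pi}\tfrac14(\cos\vt-1)\,d\vt\int\tr(A\wedge*A)=\pi E(v).
\]

Let $h(r,\alpha,\vt)\in SO(k)$ solve $\p_rh=hA^\vt_r$, with $h=I$ for large $r$. Put $B:=h^{-1}dh$, and write $B_\alpha=A^\vt_\alpha+K$ and $B_\vt=X$. Note that $B_r=A^\vt_r$, and that $B_\alpha=K$ at $r=0$. The equation $dB+B\wedge B=0$ gives
\begin{equation}\label{eq:KX}
\p_rK+[B_r,K]=-F,\qquad\p_rX+[B_r,X]=\p_\vt B_r,\qquad\p_\alpha X+[B_\alpha,X]=\p_\vt B_\alpha .
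\end{equation}
We compute $\Sigma(B)$ in two ways. Integrating by parts and using the first two equations,
\[
\Sigma(B)=\pi E(v)-2\iiint\tr(K\p_\vt B_r)=\pi E(v)-2\iiint\tr(FX)+2\iint_0\tr(KX).
\]
Using instead the last two, together with $\p_rB_\alpha-\p_\alpha B_r=-[B_r,B_\alpha]$,
\[
\Sigma(B)=W+\iint_0\tr(KX),\qquad W:=\iiint\tr(X[B_r,B_\alpha]).
\]
Therefore
\begin{equation}\label{eq:CS}
\pi E(v)-2\iiint\tr(FX)=W-\iint_0\tr(KX).
\end{equation}

\textbf{Step 2: the left side.} By \eqref{eq:KX} we have $hXh^{-1}=-\int_r^\infty h\,\p_\vt A^\vt_r\,h^{-1}dr'$. Hence $|\p_\vt h|=|X|\lesssim Y$. Since $|h-I|+|v-c|\lesssim\min(1,Y)$, we also get
\[
X=\tfrac12\sin\vt\;c^{-1}(v-c)-\tfrac12\cos\vt\int_r^\infty(*A)_r\,dr'+O(Y\min(1,Y)).
\]
The second term disappears when we pair with $F$ and integrate in $\vt$. As $v^{-1}\tau$ is skew, the left side of \eqref{eq:CS} equals
\[
\pi E(v)+\frac\pi2\int\ang{\tau,v-c}=\frac\pi2\int\ang{\cN(v),v-c}
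\]
up to an error $O(\int|\tau|Y\min(1,Y))$.

\textbf{Step 3: the right side.} Let $\kappa':=\int|\tau|Y$. Write $h(0,\alpha,\vt)=H(\alpha,\vt)h_0(\vt)$, where $h_0(\vt):=h(0,0,\vt)$. By \eqref{eq:KX}, $\p_\alpha H=\Xi H$ with $\Xi=\int_0^\infty hFh^{-1}dr$. We have $\|\Xi\|_{L^1_\alpha}\lesssim\kappa$. If $\xi(\alpha):=\int_0^\infty v^{-1}\tau\,r\,dr$, then $\Xi-\frac12\sin\vt\,\xi$ and its $\vt$-derivative are $O(\kappa')$ in $L^1_\alpha$. Solving the ordinary differential equation for $H$, we find $|H-I|\lesssim\kappa$ and
\begin{equation}\label{eq:H}
H^{-1}\p_\alpha H=\tfrac12\sin\vt\,\xi+O_{L^1_\alpha}(\kappa'+\kappa^2),\qquad H^{-1}\p_\vt H=\tfrac12\cos\vt\int_0^\alpha\xi+O(\kappa'+\kappa^2).
\end{equation}
For $\kappa_0$ small, extend $h$ to $-1\le r\le0$ by $h:=\ti Hh_0$, where $\ti H:=\exp((1+r)\log H)$. The extension is independent of $\alpha$ at $r=-1$ and for large $r$. It thus defines a Lipschitz map $\Sp^2\times\Sp^1\to SO(k)\subset SU(k)$. Let $W'$ be the integral of $\tr(B_\vt[B_r,B_\alpha])$ over $-1\le r\le0$. The form $\tr((h^{-1}dh)^3)$ has periods in $24\pi^2\Z$, so $W+W'\in8\pi^2\Z$.

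It remains to bound $W'+\iint_0\tr(KX)$. The part $X_0:=h_0^{-1}\p_\vt h_0$ of $B_\vt$ contributes $-\iint_0\tr(X_0K)$ to $W'$, because $[B_r,B_\alpha]=\p_\alpha B_r-\p_rB_\alpha$. This cancels its contribution to the boundary term. With $\ti B:=\ti H^{-1}d\ti H$ we are left with
\[
W'+\iint_0\tr(KX)=\int_{-1\le r\le0}\tr(\ti B_\vt[\ti B_r,\ti B_\alpha])+\iint_0\tr(\ti B_\alpha\ti B_\vt).
\]
The first integral is $O(\kappa^2(\kappa+\kappa'))$. In the second, the product of the leading terms in \eqref{eq:H} integrates to zero in $\vt$, and the rest is $O(\kappa\kappa'+\kappa^3)$.
\end{proof}

\section{Decay of the tension at an interior singular point}\label{sec:tension}

In this section we prove Theorem~\ref{thm:tension}. We take $x_0=0$.

\subsection{Self-similar variables}

Let $\zeta\in C_c^\infty(\Omega)$ equal $1$ near $0$ and vanish near the other singular points. Put $v(s,y):=(\zeta u)(T-e^{-s},e^{-s/2}y)$. We use the Gaussian weight of Struwe \cite{Struwe88}, $\rho:=(4\pi)^{-1}e^{-|y|^2/4}$, and write $\|\cdot\|_\rho$ and $\ang{\cdot,\cdot}_\rho$ for the norm and inner product of $L^2(\rho\,dy)$. Define
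\[
\cA:=\Delta-\tfrac12y\cdot\na,\qquad\cN:=\p_sv-\cA v,\qquad\tau:=\Delta v+\cN=\p_sv+\tfrac12y\cdot\na v .
\]
For $|y|\le ce^{s/2}$ we have $\cN=\cN(v)$ and $\tau=\cT(v)$. In that region $|\cN|\le|\na v|^2$, and $\cN$ is orthogonal to $\p_sv$, $\p_iv$ and $\tau$. Outside it all these functions are bounded, so they contribute $O(e^{-ce^s})$ to Gaussian integrals. We omit such contributions from identities; they are dominated by the term $e^{-3s}$ below. Set
\[
\Theta:=\tfrac12\|\na v\|_\rho^2,\qquad M:=\||y|\na v\|_\rho^2,\qquad Q:=\|\p_sv\|_\rho^2+e^{-3s}.
\]
Integration by parts gives
\[
\Theta'=-\|\p_sv\|_\rho^2,\qquad\ang{\p_sv,y\cdot\na v}_\rho=-\tfrac14M,\qquad M'=M-2\||y|\p_sv\|_\rho^2 .
\]
By the first identity, $\Theta$ has a limit $\Theta_\infty$, and
\[
\delta(s):=\int_s^\infty Q=\Theta(s)-\Theta_\infty+O(e^{-3s})\to0 .
\]
We abbreviate
\[
\bd(s):=\delta(s-2),\qquad\err(s):=\bd(s)^{1/8}Q(s)+e^{-3s}.
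\]
From now on $s$ is large. The second and third identities give
\begin{equation}\label{eq:M}
M\lesssim Q,\qquad M(s')\lesssim\bd(s)\quad\text{for }s'\ge s-1 .
\end{equation}
By Lemma~\ref{lem:eps} it follows that, for any fixed $R\ge2$,
\begin{equation}\label{eq:grad}
|\na v(s,y)|\le C_R\,\bd^{1/2}|y|^{-2}\qquad\text{for }\bd^{1/8}\le|y|\le2R .
\end{equation}

We split off the affine part of $v$:
\[
v=a+b\cdot y+w,\qquad a:=\int v\rho,\qquad b_i:=\frac12\int y_iv\rho .
\]
Then $w$ is orthogonal to affine functions in $L^2(\rho)$. Let $n:=\int\cN\rho$ and $p_i:=\int y_i\cN\rho$. The equation for $v$ becomes
\begin{equation}\label{eq:w}
a'=n,\qquad b'=\tfrac12(p-b),\qquad\p_sw=\tau-\tfrac12y\cdot\na w-n-\tfrac12p\cdot y,\qquad\Delta w=\tau-\cN .
\end{equation}
Apply the Gaussian Poincar\'e inequality to an $H^1$ extension of $v|_{\{|y|\ge1\}}$, and Hardy's inequality in $B_2$. This gives $\|v-a\|_\rho^2\lesssim M$. Moreover $\int v^T\p_sv\,\rho=\int\dv(\rho\,v^T\na v)=0$, so that $a'=\int(v-a)v^T\p_sv\,\rho$. Hence
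\begin{equation}\label{eq:small}
|b|^2+\|w\|_\rho^2\lesssim M,\qquad|p|^2\lesssim Q,\qquad|n|^2\lesssim\bd\,Q .
\end{equation}

\subsection{A system of differential inequalities}

Let $R\ge2$ and $\mathbb A_R:=\{R^{-1}\le|y|\le R\}$. We follow the quantities
\begin{gather*}
m:=\int\chi|y|^2|\na w|^2,\qquad q:=\int\chi|\tau|^2,\qquad H:=\frac12\int\chi|\na w|^2-4\pi\Theta_\infty,\\
Z:=|p|^2+\|w\|_{H^1(\mathbb A_R)}^2+\|\tau\|_{L^2(\mathbb A_R)}^2,\qquad G:=16\pi|b|^2-m .
\end{gather*}
The bounds above show that $m\lesssim M$, $q\lesssim Q$ and $Z\le C_RQ$. Since $|\chi-4\pi\rho|\lesssim|y|^2\rho$, we also have
\begin{equation}\label{eq:H0}
|H|\lesssim\delta+M\lesssim\bd .
\end{equation}

\begin{lem}\label{lem:system}
With implicit constants independent of $R$,
\begin{align}
G'&=-16\pi|b|^2-m+O\big(R^{-2}q+\sqrt{mZ}+Z+\err\big),\label{eq:a}\\
H'&=-q+O(Z),\label{eq:b}\\
|H|&\lesssim\sqrt{q(m+Z)}+Z+\err,\label{eq:c}\\
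\delta&\lesssim|H|+|b|^2+Z+R^{-2}Q+\err.\label{eq:d}
\end{align}
\end{lem}

\begin{proof}
In the integrations by parts below, the terms containing $\na\chi$ are $O(Z)$. Let $\Gamma:=\int\chi\ang{\cN,b\cdot y}$. Then
\[
\Gamma=4\pi\ang{p_i,b_i}+O(|b|M)=4\pi\ang{p_i,b_i}+O(\err).
\]
The Pohozaev identity gives $\int\chi\ang{\Delta w,y\cdot\na w}=O(Z)$. Since $\ang{\cN,y\cdot\na w}=-\ang{\cN,b\cdot y}$, this means
\begin{equation}\label{eq:Gamma}
\Gamma=-\int\chi\ang{\tau,y\cdot\na w}+O(Z).
\end{equation}
We differentiate $m$ using \eqref{eq:w}. The term $-\frac12y\cdot\na w$ contributes $m+O(Z)$, and the affine terms contribute $O(|p|\sqrt m)$. Since $\ang{\Delta w,\tau}=|\tau|^2$, the term $\tau$ contributes
\[
-2\int\chi|y|^2|\tau|^2-4\int\chi\ang{y\cdot\na w,\tau}+O(Z)=4\Gamma+O(R^{-2}q+Z).
\]
On the other hand, $(16\pi|b|^2)'=-16\pi|b|^2+4\Gamma+O(\err)$. The terms $4\Gamma$ cancel in $G'$, which proves \eqref{eq:a}. The same computation with the weight $\chi$ proves \eqref{eq:b}, because $|\int\chi\na w|\lesssim\sqrt Z$. For \eqref{eq:d} we write
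\[
4\pi\Theta\le\frac12\int\chi|\na v|^2+2\pi\int_{|y|\ge1}|\na v|^2\rho\le\frac12\int\chi|\na w|^2+C(|b|^2+Z+R^{-2}M).
\]

We turn to \eqref{eq:c}. At times when $Q\ge\bd^{1/2}$ it follows from \eqref{eq:H0}. So assume that $Q\le\bd^{1/2}$. By \eqref{eq:M}, \eqref{eq:grad} and elliptic regularity, $\|v-a\|_{H^2(B_2\setminus B_1)}\lesssim\sqrt Q$. Let $c$ be a value of $v$ on this annulus, so that $|c-a|\lesssim\sqrt Q$. Define $\ti v:=v$ on $B_1$, $\ti v:=c\exp(\chi\log(c^{-1}v))$ on $B_2\setminus B_1$, and $\ti v:=c$ elsewhere. Then
\[
\|\cT(\ti v)\|_{L^2}+\||y|\na\ti v\|_{L^2}\lesssim\sqrt Q\le\bd^{1/4}.
\]
We apply Lemma~\ref{lem:quant} to $\ti v$. Its last two error terms are $O(Q^{3/2})=O(\err)$. Let $r_1:=\bd^{1/8}$. Outside $B_{r_1}$ we have $Y\lesssim\bd^{1/4}$ by \eqref{eq:grad}, so this region contributes $O(\err)$ to the first error term. Inside $B_{r_1}$ we use
\[
Y\le\int_r^1|\na w|\,dr'+|b|+\int_1^2|\na\ti v|\,dr',\qquad\text{so that}\quad\|Y\|_{L^2(B_{r_1})}\lesssim\sqrt m+r_1\sqrt Q .
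\]
This region therefore contributes $O(\sqrt{qm}+\err)$. On $B_2\setminus B_1$ the integrals of $|\cN||v-c|$ and $|\cN(\ti v)||\ti v-c|$ are $O(Q^{3/2})$. We conclude that
\[
\dist\Big(\frac12\int\chi\ang{\cN,v-c},\,8\pi\Z\Big)\lesssim\sqrt{qm}+\err .
\]
Next, we integrate by parts and insert $w=(v-c)+(c-a)-b\cdot y$:
\[
\int\chi|\na w|^2=\int\chi\ang{\cN,v-c}+\Big\langle\int\chi\cN,\,c-a\Big\rangle-\Gamma-\int\chi\ang{\tau,w}+O(Z).
\]
The second term is $O((|n|+M)\sqrt Q)=O(\err)$. By \eqref{eq:Gamma}, $|\Gamma|\lesssim\sqrt{qm}+Z$. By Hardy's inequality, $\|w\|_{L^2(B_2)}^2\lesssim m+Z$. Hence $\dist(H+4\pi\Theta_\infty,8\pi\Z)$ is bounded by the right side of \eqref{eq:c}.

If the times with $Q\le\bd^{1/2}$ form a bounded set, there is nothing more to prove. Otherwise, both $H$ and the right side of \eqref{eq:c} tend to zero along them, so $4\pi\Theta_\infty\in8\pi\Z$. The distance above then equals $|H|$ for large $s$.
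\end{proof}

Fix a large $s_0$, which may depend on $R$. For $\alpha\in[0,1]$ and $s_1>s_0$ put
\[
\varpi(s):=e^{\alpha\min(s,s_1)},\qquad I[f]:=\int_{s_0}^\infty f\,\varpi\,ds .
\]
Note that $0\le\varpi'\le\alpha\varpi$. No constant below depends on $s_1$.

\begin{lem}\label{lem:Z}
For every $\eta>0$ we have $I[Z]\le\eta\,I[m]+C_{R,\eta}(1+I[\err])$.
\end{lem}

\begin{proof}
We first estimate $p$. Let $\bd^{1/4}\le r\le\bd^{1/8}$ and $\chi_r:=\chi(\cdot/r)$. Then $4\pi p_i=\int y_i\chi_r\cN+O(M/r)$. Insert $\cN=\tau-\Delta v$ and integrate by parts twice. The function $\Delta(y_i\chi_r)$ is $O(1/r)$, has mean zero, and is supported in $B_{2r}\setminus B_r$. Poincar\'e's inequality on this annulus gives
\[
|p|\lesssim M/r+r^2\sqrt Q+\||y|\na w\|_{L^2(B_{2r}\setminus B_r)} .
\]
There are $\simeq|\log\bd|$ disjoint annuli of this kind. Choosing the best one,
\begin{equation}\label{eq:p}
|p|^2\lesssim m/|\log\bd|+\err .
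\end{equation}

Next we estimate $w$ in the weak norm
\[
\|w\|_*:=\sup\{\ang{w,f}_\rho: f\in C_c^\infty,\ \|\na^2f\|_\infty\le1\}.
\]
Given such an $f$, let $f_\sigma$ be $e^{\sigma\cA}f$ minus its projection onto affine functions. Since $\na^2e^{\sigma\cA}=e^{-\sigma}e^{\sigma\cA}\na^2$, we have $|\na^2f_\sigma|\le e^{-\sigma}$. Both $f_\sigma$ and $\na f_\sigma$ have Gaussian mean zero, so $|f_\sigma(0)|+|\na f_\sigma(0)|\lesssim e^{-\sigma}$. Taylor's formula gives $|\ang{\cN,f_\sigma}_\rho|\lesssim e^{-\sigma}(|n|+|p|+M)$. By Duhamel's formula,
\[
\|w(s)\|_*\le Ce^{-s}+C\int_{s_0}^se^{-(s-s')}\big(|p|+\err^{1/2}\big)(s')\,ds' .
\]
As $\varpi(s)\le e^{s-s'}\varpi(s')$ for $s\ge s'$, Young's inequality yields $I[\|w\|_*^2]\le C(1+I[|p|^2+\err])$.

Finally, $(\p_s-\cA)w=\cN-n-\frac12p\cdot y$, and $\|\cN\|^2_{L^2(\mathbb A_{2R})}\le C_R\,\err$ by \eqref{eq:grad}. The norm $\|w\|_*$ controls $\|w\|_{H^{-4}(B_{2R})}$. Interior parabolic estimates therefore give
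\[
\int_j^{j+1}\|w\|_{H^2(\mathbb A_R)}^2\,ds\le C_R\int_{j-1}^{j+1}\big(\|w\|_*^2+|p|^2+\err\big)\,ds .
\]
Since $\tau=\Delta w+\cN$, summing over $j$ gives $I[Z]\le C_R(1+I[|p|^2+\err])$. We conclude by \eqref{eq:p}, because $\bd\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tension}]
The weight $\varpi$ is bounded and $Q$ is integrable, so all the integrals below are finite. Also $G$, $H$ and $\delta$ tend to zero. Multiply \eqref{eq:b} by $\varpi$, integrate by parts, and use \eqref{eq:c}. This gives
\[
I[q]+I[|H|]\le C_R+C\,I[m+Z+\err].
\]
Do the same with \eqref{eq:a}, using $\varpi'G\le16\pi\alpha\varpi|b|^2$:
\[
16\pi(1-\alpha)I[|b|^2]+\tfrac12I[m]\le C_R+CR^{-2}I[q]+C\,I[Z+\err].
\]
Since $\delta'=-Q$, \eqref{eq:d} gives
\[
I[Q]\le C_R+CR^{-2}I[Q]+C\,I[|H|+|b|^2+Z+\err].
\]
In these three bounds $C$ is independent of $R$. We fix $R$ large, and then $\eta$ small in Lemma~\ref{lem:Z}. The result is
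\begin{equation}\label{eq:closed}
(1-\alpha)I[Q]+I[m+q]\le C(1+I[\err]).
\end{equation}

First take $\alpha=9/10$. As $\bd\to0$, the term $I[\err]$ can be absorbed into the left side, up to a constant. Letting $s_1\to\infty$ we get $\int e^{9s/10}Q\,ds<\infty$, and so $\bd\lesssim e^{-9s/10}$. Because $1-\frac9{80}<\frac9{10}$, it follows that $\int e^s\err\,ds<\infty$. Now take $\alpha=1$ in \eqref{eq:closed} to obtain
\[
\int_{s_0}^\infty e^s(m+q)\,ds<\infty .
\]
We have $ds=dt/(T-t)$ and $e^sq=\int\chi(e^{s/2}x)|\p_tu|^2dx$. This proves the bound on the tension.

By \eqref{eq:local}, $\frac12\int\chi|\na v|^2\to\fm(0)\ge\eps_0$. The energy of $v$ in $B_2\setminus B_r$ is at most $Cm/r^2+o(1)$. Hence $\lam_{x_0}(t)^2\lesssim(T-t)\,m$, that is, $\lam_{x_0}(t)^2/(T-t)^2\lesssim e^sm$.
\end{proof}

\section{Frozen intervals and the linearized flow}\label{sec:frozen}

We now assume (U), and fix $g\in\cG$ with $T:=T_+(g)\le T_1$. Let $\bar E$ be as in Lemma~\ref{lem:energy}. We call a constant \emph{uniform} if it depends only on $N$ and $\bar E$. Other constants may depend on $\Omega$ and $u$, but never on the index $n$ introduced below. There are two cases.

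\emph{Interior case: $S\subset\Omega$.} We let $x_*$ be any point of $\p\Omega$, and put $U:=\Omega$ and $\zeta:=1$.

\emph{Boundary case: $S\cap\p\Omega\ne\emptyset$.} We choose $x_*\in S\cap\p\Omega$, and a small $r_*$ such that $B_{4r_*}(x_*)\cap S=\{x_*\}$. We let $U$ be a smooth domain with $\Omega\cap B_{2r_*}(x_*)\subset U\subset\Omega\cap B_{3r_*}(x_*)$, and put $\zeta:=\chi((\cdot-x_*)/r_*)$.

In both cases set $\eps_1:=\eps_0/4$ and
\[
r(t,x):=\sup\{r: E(u(t);B_r(x))\le\eps_1\},\qquad\lam(t):=\min_{x\in\overline U}r(t,x).
\]
The function $r(t,\cdot)$ is $1$-Lipschitz, and $\lam(t)\le\lam_{x_0}(t)$ for $x_0\in S\cap\overline U$.

\subsection{Frozen intervals}

\begin{lem}\label{lem:intervals}
There are $t_n\to T$, $d_n>0$ and $P_n\to\infty$ such that, with $\lam_n:=\lam(t_n)$, the intervals $I_n:=[t_n,t_n+P_nd_n\lam_n]$ lie in $[0,T)$ and
\begin{equation}\label{eq:D}
D_n:=d_n/\lam_n\gtrsim\log(1/\lam_n)\to\infty .
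\end{equation}
Uniformly for $t,t'\in I_n$, $x\in\overline\Omega$ and $r\ge\lam_n/2$,
\begin{gather}
E(u(t');B_r(x))\le E(u(t);B_{2r}(x))+o(1),\label{eq:fr1}\\
\|u(t')-u(t)\|_{L^2(B_{\lam_n}(x)\cap\Omega)}=o(\lam_n).\label{eq:fr2}
\end{gather}
In the interior case $d_n=2\operatorname{diam}\Omega$. In the boundary case $P_nd_n\to0$ and $L(t_n)/d_n\to0$.
\end{lem}

\begin{proof}
For $f\ge0$ let $f^*(t):=\sup_{h>0}h^{-1}\int_t^{t+h}f$. By the maximal theorem, $\|f^*\|_{L^2}\lesssim\|f\|_{L^2}$.

\emph{Boundary case.} Let $f(t):=\|\p_tu(t)\|_{L^2(\Omega)}=-L'(t)$, extended by zero. We claim that
\[
\liminf_{t\to T}f^*L\log(1/L)=0 .
\]
Otherwise $\int^Tf^*f\gtrsim\int^T|L'|/(L\log(1/L))=\infty$, which is impossible since $f\in L^2$. Choose $t_n$ realizing the lower limit, and put $d_n:=L(t_n)\log(1/L(t_n))$. Then \eqref{eq:D} follows from \eqref{eq:lam-L}. Let $P_n\to\infty$ so slowly that $P_nd_n(1+f^*(t_n))\to0$. Then $\int_{I_n}f=o(\lam_n)$. This is less than $L(t_n)$, so $I_n\subset[0,T)$. It also gives \eqref{eq:fr2} and, by \eqref{eq:local}, \eqref{eq:fr1}.

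\emph{Interior case.} Let $\theta_n:=2^{-n}$ and $J_n:=[T-2\theta_n,T-\theta_n]$. For $t\in J_n$ let $f_n(t)$ be the $L^2$ norm of $\p_tu(t)$ on $\{\dist(\cdot,S)<\sqrt{\theta_n}\}$, and let $f_n=0$ off $J_n$. Theorem~\ref{thm:tension}, applied at each point of $S$, shows that
\[
\theta_n^{-1}\int_{J_n}\big(f_n^2+\lam^2/\theta_n^2\big)\,dt\to0 .
\]
So there are $t_n$ in the first half of $J_n$, and $P_n\to\infty$, such that $P_n(f_n^*(t_n)+\lam_n/\theta_n)\to0$. Then $|I_n|=o(\theta_n)$, $I_n\subset J_n$, and $\int_{I_n}f_n=o(\lam_n)$.

If $r\ge\sqrt{\theta_n}/10$, then \eqref{eq:fr1} follows from \eqref{eq:local}, because $L(t_n)=o(\sqrt{\theta_n})$. Now let $r<\sqrt{\theta_n}/10$. If $\dist(x,S)\le\sqrt{\theta_n}/2$, both \eqref{eq:fr1} and \eqref{eq:fr2} follow from $\int_{I_n}f_n=o(\lam_n)$. For the remaining $x$, \eqref{eq:away} shows that the energy in $B_{\sqrt{\theta_n}/10}(x)$ is $o(1)$ after time $T-3\theta_n$. This gives \eqref{eq:fr1}. By Lemma~\ref{lem:eps} it also gives $|\p_tu|\lesssim1/\theta_n$ near $x$, and hence \eqref{eq:fr2}.
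\end{proof}

From now on we use the rescaled variables $(t-t_n)/\lam_n^2$ and $(x-x_*)/\lam_n$. We keep the names $t$, $x$, $u$, $U$, and so on. We take $n$ large and write $D=D_n$ and $P=P_n$. The interval $I_n$ becomes $[0,PD]$. By \eqref{eq:D}, the area of $U$ and any fixed power of $\lam_n^{-1}$ are at most $e^{CD}$. We write $\|\cdot\|$ for the norm of $L^2(U)$. With $A=u^{-1}\na u$ and $A^0:=A(D,\cdot)$, define
\[
\fq(W):=\int_U\big(|\na W|^2-\ang{[A^0_i,\p_iW],W}\big),\qquad W\in H_0^1(U;\R^{k\times k}).
\]

\begin{lem}\label{lem:frozen}
The following hold on $[D,PD]\times U$.
\begin{itemize}
\item[(i)] For each $j\ge1$ and all large $n$, $|\na^ju|$ is bounded by a uniform constant. There are points $z_1,\dots,z_J$, with $J\le\bar E/\eps_1$, such that
\[
|\na u|^2+|\p_tu|\lesssim\mu(x):=D^{-1}+\sum_{j=1}^J\ang{x-z_j}^{-2}.
\]
\item[(ii)] $\sup(|A-A^0|+|\p_tu|)\to0$, and $\sup_{|x|\ge D}|A|\to0$.
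\item[(iii)] There are a uniform $\beta_0>0$ and a non-zero $\psi_*\in C_c^\infty(U)$ such that $u(PD)\psi_*$ is tangent to $N$ and $\fq(\psi_*)\le-\beta_0\|\psi_*\|^2$.
\end{itemize}
\end{lem}

\begin{proof}
Let $r(x)\ge1$ be the rescaled version of $r(t_n,x)$. Let $z_1$ minimize $r$ on $\overline U$. Inductively, let $z_{j+1}$ minimize $r$ among the $x\in\overline U$ for which $B_{r(x)}(x)$ misses the balls $B_{r(z_1)}(z_1),\dots,B_{r(z_j)}(z_j)$. Each of these balls carries energy $\eps_1$, so the process stops after $J\le\bar E/\eps_1$ steps. For each $x\in\overline U$, the ball $B_{r(x)}(x)$ meets a chosen ball of radius at most $r(x)$. Thus $r(x)\gtrsim\min_j\ang{x-z_j}$. By \eqref{eq:fr1}, Lemma~\ref{lem:eps} applies with radius $\frac12\min(r(x),\sqrt D)$, and (i) follows.

The first part of (ii) follows from (i) and \eqref{eq:fr2} by interpolation. The second part is vacuous in the interior case. In the boundary case it holds because \eqref{eq:away} gives $r(x)\ge D/2$ for $|x|\ge D$. In particular $|z_1|<D$, so $z_1$ is far from $\p U\setminus\p\Omega$.

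For (iii), note that $E(u(PD);B_2(z_1))\ge\eps_1-o(1)$ by \eqref{eq:fr1}. By (i) and (ii), every subsequence of $u(PD,z_1+\cdot)$ has a further subsequence converging locally smoothly to a harmonic map $\omega$, with
\begin{equation}\label{eq:class}
E(\omega)\le\bar E,\qquad|\na\omega|\le C,\qquad E(\omega;B_2)\ge\eps_1 .
\end{equation}
Its domain is either $\R^2$ or a half-plane on whose boundary $\omega$ is constant. The half-plane is excluded by Lemaire's argument \cite{Lemaire}: the Hopf differential reflects to an integrable entire function and so vanishes, whence $\na\omega=0$ on the boundary, and $\omega$ is constant by unique continuation.

A harmonic map $\omega:\R^2\to N$ satisfying \eqref{eq:class} extends to $\Sp^2$ by \cite{SU}, and so is unstable. The second variation is conformally invariant and points have zero capacity, so there is a compactly supported negative direction $\omega\xi$. As $N$ is totally geodesic, the second variation equals
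\[
\int\big(|\na\xi|^2-\ang{[\omega^{-1}\p_i\omega,\p_i\xi],\xi}\big).
\]
Projecting $\omega\xi$ to the tangent spaces along a nearby map changes the Rayleigh quotient only slightly. The class \eqref{eq:class} is compact in $C^\infty_{\rm loc}$, so (iii) holds with a uniform $\beta_0$.
\end{proof}

\subsection{Invariant cones}

Let $\cL:=-\Delta-[A^0_i,\p_i\,\cdot\,]-\frac12[\dv A^0,\cdot\,]$ be the self-adjoint Dirichlet operator of the form $\fq$. We have $\fq(W)\ge\frac12\|\na W\|^2-C\int|A^0|^2|W|^2$, and $\int|A^0|^4\lesssim\bar E$. The Lieb--Thirring inequality \cite{LT} bounds the sum of the absolute values of the negative eigenvalues of $-\Delta-V$ on $\R^2$ by $C\int V^2$. So $\cL$ has a uniformly bounded number of eigenvalues below $-\beta_0/4$. Hence there are a uniform $\gamma>0$ and some $\beta=\beta_n\in[\beta_0/4,\beta_0/2]$ such that $\cL$ has no spectrum in $(-\beta-\gamma,-\beta+\gamma)$.

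Let $\Pi$ be the spectral projection of $\cL$ onto $(-\infty,-\beta)$, and put
\[
G_\Lambda(W):=\Lambda\|\Pi W\|^2-\|(1-\Pi)W\|^2 .
\]
Since $\cL\ge-C$, Lemma~\ref{lem:frozen}(iii) gives $G_\Lambda(\psi_*)\ge0$ for a uniform $\Lambda\ge1$, which we now fix.

\begin{lem}\label{lem:cone}
There are uniform $\eps_*,c>0$ with the following property. Suppose that on some time interval $W$ vanishes on $\p U$ and $\|\p_tW+\cL W\|\le\eps_*\|W\|_{H^1}$. Then
\begin{equation}\label{eq:cone1}
\frac d{dt}G_\Lambda(W)\ge2\beta G_\Lambda(W)+c\|W\|^2 .
\end{equation}
If $G_\Lambda(W(t_0))\ge0$, then
\begin{equation}\label{eq:cone2}
\|W(t')\|\ge c\,e^{(\beta+c)(t'-t)}\|W(t)\|\qquad\text{for }t_0\le t\le t'.
\end{equation}
\end{lem}

\begin{proof}
Let $W_-:=(1-\Pi)W$. By the spectral gap, $\fq(W_-)+\beta\|W_-\|^2\ge\gamma\|W_-\|^2$. It follows that
\[
\|W\|_{H^1}^2\lesssim\|\Pi W\|^2+\fq(W_-)+\beta\|W_-\|^2 .
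\]
On the other hand,
\[
\frac d{dt}G_\Lambda-2\beta G_\Lambda\ge2\Lambda\gamma\|\Pi W\|^2+2\big(\fq(W_-)+\beta\|W_-\|^2\big)-2\Lambda\eps_*\|W\|_{H^1}^2 .
\]
For $\eps_*$ small this proves \eqref{eq:cone1}, and the same inequality for $G_{2\Lambda}$. In particular the condition $G_\Lambda\ge0$ is preserved. Under that condition $G_{2\Lambda}\simeq\|W\|^2$, and \eqref{eq:cone2} follows from Gronwall's inequality after decreasing $c$.
\end{proof}

Let $\mathcal J$ be the Jacobi operator of $u(t)$. Solve the backward problem $\na_t\Psi=\mathcal J\Psi$ for sections of $u^*TN$ over $[D,PD]\times U$, with $\Psi=0$ on $\p U$ and $\Psi(PD)=u(PD)\psi_*$. Write $\Psi=u\psi$. As $N$ is totally geodesic, we may compute in $O(k)$, where
\[
\na_t\Psi=u\big(\p_t\psi+\tfrac12[\dv A,\psi]\big),\qquad\mathcal J\Psi=-u\big(\Delta\psi+[A_i,\p_i\psi]+\tfrac12[\dv A,\psi]\big).
\]
Thus
\begin{equation}\label{eq:adjoint}
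-\p_t\psi=\Delta\psi+\p_i[A_i,\psi].
\end{equation}
By Lemma~\ref{lem:frozen}(ii), Lemma~\ref{lem:cone} applies to $\psi$ with time reversed. We normalize $\psi_*$ so that $\|\psi(2D)\|=1$. Then
\begin{equation}\label{eq:psi}
\|\psi(t)\|\lesssim e^{-(\beta+c)(t-2D)}\quad\text{for }t\ge2D,\qquad\|\psi\|_{C^j([D,3D]\times U)}\le C_je^{CD},
\end{equation}
where the second bound follows from the energy estimate and parabolic regularity.

Let $t_*$ be a constant such that $\|\psi(2D+t_*)\|\le\frac12$. By \eqref{eq:adjoint}, $-\frac d{dt}\|\psi\|^2\le C\int|A|^2|\psi|^2$. Since $A$ is bounded, and tends to zero outside $B_D$, we obtain
\begin{equation}\label{eq:mass}
\int_{2D}^{2D+t_*}\!\!\int_{U\cap B_D}|\psi|^2\gtrsim1 .
\end{equation}

\subsection{Observation from the boundary}

By the exterior ball condition there are $c_0=c_0(\Omega)\in(0,1)$ and a point $z$ with $|z|=c_0D$ such that $\varrho(x):=|x-z|/D\ge c_0$ on $U$. Let $\chi_*(t,x)$ be a cut-off whose derivatives are bounded independently of $n$, with
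\[
\chi_*=1\text{ on }\{|t-2D|\le D/2,\ \varrho\le4\},\qquad\supp\chi_*\subset\{|t-2D|<D,\ \varrho<5\}.
\]
For large $n$ we have $\zeta=1$ on $\supp\chi_*$, and the part of $\p U$ meeting $\supp\chi_*$ lies in $\p\Omega$.

\begin{prop}\label{prop:obs}
We have $\displaystyle\int_D^{3D}\!\!\int_{\p U}\chi_*^2|\p_\nu\psi|^2\ge e^{-CD}$.
\end{prop}

The proof follows the usual scheme for parabolic Carleman estimates \cite{FI}. With a standard weight, a first order coefficient of size one would cost $e^{CD^2}$. The extra term $\varphi$ in our weight reduces this to $e^{CD}$, the order known for eigenfunctions from the work of Donnelly and Fefferman \cite{DF}.

\begin{proof}
The function $\varphi_0(x):=2\ang x-\log\ang x$ satisfies
\[
|\na\varphi_0|\le2,\qquad\na^2\varphi_0\ge\ang x^{-2}I,\qquad|\na^4\varphi_0|\lesssim\ang x^{-2}.
\]
For a small constant $\kappa$ and a large constant $K$, set
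\[
\varphi:=\kappa\sum_{j=1}^J\big(\varphi_0(x-z_j)-\varphi_0(z_j)\big),\qquad\Phi:=K\Big(\frac D\varrho+\varphi-\frac{4(t-2D)^2}{c_0D}\Big).
\]
With $\mathbf n:=(x-z)/|x-z|$ we have
\[
\na(D/\varrho)=-\varrho^{-2}\mathbf n,\qquad\na^2(D/\varrho)=\frac{3\mathbf n\otimes\mathbf n-I}{D\varrho^3}.
\]
We fix $\kappa$ so small that, where $c_0\le\varrho\le5$,
\[
|\varphi|\le D/100,\qquad|\na\Phi|\simeq K,\qquad(\mathbf n\cdot\na\Phi)^2\ge\tfrac{11}{12}|\na\Phi|^2 .
\]
Put $h:=3K/(D\varrho^3)$. In the same region,
\begin{equation}\label{eq:convex}
4\na^2\Phi+2hI\gtrsim K\mu I,\qquad4\na^2\Phi(\na\Phi,\na\Phi)-2h|\na\Phi|^2\gtrsim K^3\mu .
\end{equation}

Let $f:=e^\Phi\chi_*\psi$. Then $e^\Phi(\p_t+\Delta)(\chi_*\psi)=S_1f+S_2f+hf$, where
\[
S_1:=\Delta+|\na\Phi|^2-\p_t\Phi,\qquad S_2:=\p_t-2\na\Phi\cdot\na-\Delta\Phi-h .
\]
We integrate by parts over $[D,3D]\times U$, using $\p_t\na\Phi=0$ and $f|_{\p U}=0$:
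\begin{align*}
2\iint\ang{S_1f,S_2f}={}&\iint(4\na^2\Phi+2hI)(\na f,\na f)+\iint\big(4\na^2\Phi(\na\Phi,\na\Phi)-2h|\na\Phi|^2\big)|f|^2\\
&+\iint\big(\p_t^2\Phi+2h\p_t\Phi-\Delta^2\Phi-\Delta h\big)|f|^2-2\int\!\!\int_{\p U}\p_\nu\Phi\,|\p_\nu f|^2 .
\end{align*}
The coefficient in the third integral is $O(K^2\mu)$, and so is $h^2$. For large $K$, \eqref{eq:convex} therefore gives
\[
\iint\mu\big(K|\na f|^2+K^3|f|^2\big)\lesssim\iint e^{2\Phi}|(\p_t+\Delta)(\chi_*\psi)|^2+K\int\!\!\int_{\p U}|\p_\nu f|^2 .
\]
By \eqref{eq:adjoint} and Lemma~\ref{lem:frozen}(i), $|(\p_t+\Delta)\psi|^2\lesssim\mu(|\na\psi|^2+|\psi|^2)$. Apart from terms containing derivatives of $\chi_*$, this contributes $O(\iint\mu(|\na f|^2+K^2|f|^2))$, which is absorbed for large $K$.

On the support of the derivatives of $\chi_*$ we have $\Phi\le0.26KD$. On the region in \eqref{eq:mass} we have $\varrho\le2$, so $\Phi\ge0.48KD$ there. Using $\mu\ge1/D$, \eqref{eq:psi} and \eqref{eq:mass}, we arrive at
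\[
D^{-1}e^{0.96KD}\lesssim e^{0.52KD+CD}+e^{CKD}\int\!\!\int_{\p U}\chi_*^2|\p_\nu\psi|^2 ,
\]
with $C$ independent of $K$. Fixing $K$ large completes the proof.
\end{proof}

\section{Conclusion of the proof}\label{sec:conclusion}

For $g\in\cG$ let $\cD(g):=\int_0^{T_+(g)}\|\p_tu\|^2_{L^2(\Omega)}dt$ be the energy dissipated before the first singular time. If $T_+(g)<\infty$, let $\fm_\p(g):=\sum_{x\in S\cap\p\Omega}\fm(x)$.

\begin{prop}\label{prop:drop}
Assume \emph{(U)} and $T_+(g)\le T_1$. There are a uniform constant $c_*>0$, times $t_n\to T_+(g)$, and data $g_n\to g$ in $\cG$ with $g_n=g$ for $t\le t_n$, such that for each large $n$ one of the following holds:
\begin{itemize}
\item[(a)] $\cD(g_n)\ge\cD(g)+c_*$;
\item[(b)] $T_+(g_n)<T_+(g)$, $\ \cD(g_n)\ge\cD(g)-o(1)$, and $\fm_\p(g_n)\le\fm_\p(g)-\eps_0/3$.
\end{itemize}
\end{prop}

\begin{proof}
We keep the notation and the rescaled variables of Section~\ref{sec:frozen}.

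\textbf{Step 1: the perturbation.} Let $\eta:=e^{-\sqrt PD}$ and
\[
g_n:=g\exp(-\eta\chi_*^2\p_\nu\psi),
\]
with $g_n=g$ off $\supp\chi_*$. Since $\Psi$ vanishes on $\p U$, the vector $g\,\p_\nu\psi=\na_\nu\Psi$ is tangent to $N$. As $N$ is totally geodesic, $g_n\in\cG$. By \eqref{eq:psi} and \eqref{eq:D}, the $C^j$ norm of $g_n-g$ in the original variables is at most $\eta e^{C_jD}$. This tends to zero, so $g_n\to g$.

Let $\ti u$ be the solution with data $g_n$. It equals $u$ for $t\le D$, so $\cD(g_n)\ge\cD(g)-o(1)$. Steps 1--3 are understood to hold for as long as $\ti u$ exists. Write $u^{-1}\ti u=I+w$. A computation from \eqref{eq:hf} gives
\begin{equation}\label{eq:diff}
\p_tw=\Delta w+[A_i,\p_iw]+\p_iw\big(A_i-(I+w)^{-1}A_i(I+w)\big)-\p_iw\,(I+w)^{-1}\p_iw .
\end{equation}
We claim that $W:=\zeta w$ satisfies, on $[D,PD]\times U$,
\begin{equation}\label{eq:W}
\begin{gathered}
\p_tW=\Delta W+[A_i,\p_iW]+\mathcal R+f,\\
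|\mathcal R|\lesssim(|W|+|\na W|)|\na W|,\qquad\|f(t)\|_{L^2\cap L^\infty}\le e^{-PD}.
\end{gathered}
\end{equation}
In the interior case this holds with $f=0$.

In the boundary case we return briefly to the original variables. We collect in $f$ all the remaining terms supported in $r_*\le|x-x_*|\le2r_*$. A fixed larger annulus contains no point of $S$. By the one-sided form of \eqref{eq:local} and Lemma~\ref{lem:eps}, $\na u$ and $\na\ti u$ are bounded there for $t\in I_n$, independently of $n$. So $|\p_tw-\Delta w|\le C|\na w|$ and $|w|\le C$ in that annulus. Moreover $w=0$ at $t=t_n$, and on the part of $\p\Omega$ lying in the annulus. The standard Gaussian bound, proved by an energy estimate with an exponential weight, gives $|w|+|\na w|\le Ce^{-c/|I_n|}$ on $\supp f$. Since $1/|I_n|=PD/(Pd_n)^2$ and $Pd_n\to0$, the claim follows.

\textbf{Step 2: entering the cone.} Let $K_1>3$ be a constant and $t_2:=K_1D$. The boundary values of $W$ are $-\eta\chi_*^2\p_\nu\psi+O(\eta^2e^{CD})$, and they vanish for $t\ge3D$. Parabolic estimates on unit time intervals and a continuity argument give
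\[
\|W(t)\|_{C^1}+\|W(t)\|\le\eta e^{Ct}\qquad\text{for }D\le t\le t_2 .
\]
Here $C$ is independent of $K_1$, and the right side tends to zero because $P\to\infty$. We pair \eqref{eq:W} with $\psi$ and use \eqref{eq:adjoint}. For $3D\le t\le t_2$, Green's formula gives
\[
\int_U\ang{W(t),\psi(t)}=\eta\int\!\!\int_{\p U}\chi_*^2|\p_\nu\psi|^2+O\big((\eta^2+e^{-PD})e^{CK_1D}\big).
\]
By Proposition~\ref{prop:obs} the first term dominates. Using \eqref{eq:psi}, we find $C_1$ independent of $K_1$ such that
\begin{equation}\label{eq:lower}
\|W(3D)\|\le\eta e^{C_1D},\qquad\|W(t)\|\ge\eta e^{-C_1D}e^{(\beta+c)(t-3D)}\quad\text{for }3D\le t\le t_2 .
\end{equation}
In particular $\|f\|=o(\|W\|)$ on this interval. By \eqref{eq:W} and Lemma~\ref{lem:frozen}(ii),
\begin{equation}\label{eq:pert}
\|\p_tW+\cL W\|\le\big(o(1)+C\|W\|_{C^1}\big)\|W\|_{H^1}+\|f\| ,
\end{equation}
with $C$ uniform. So Lemma~\ref{lem:cone} applies on $[3D,t_2]$. Integrating \eqref{eq:cone1} and using \eqref{eq:lower},
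\[
e^{-2\beta(t_2-3D)}G_\Lambda(W(t_2))\ge-\eta^2e^{2C_1D}+c\,\eta^2e^{-2C_1D}\int_{3D}^{t_2}e^{2c(t-3D)}dt .
\]
We fix $K_1$ so large that the right side is positive.

\textbf{Step 3: growth to a fixed size.} Let $\sigma>0$ be small. While $\|W\|_{C^1}\le1$ we have $|\p_tW-\Delta W|\le C|\na W|+|f|$. Local parabolic estimates then give, for $t\ge t_2$ and with a uniform constant,
\[
\|W(t)\|_{C^1}\le C\sup_{[t-1,t]}\big(\|W\|+\|f\|_\infty\big).
\]
Hence $\|W\|_{C^1}\le C\sigma$ as long as $\|W\|\le\sigma$. We fix a uniform $\sigma$ so small that the coefficient in \eqref{eq:pert} is then at most $\eps_*/2$. By continuity, \eqref{eq:cone2} holds from time $t_2$ until $\|W\|$ reaches $\sigma$. Indeed, \eqref{eq:cone2} and \eqref{eq:lower} keep $\|W\|\gtrsim\eta e^{-C_1D}$, which is much larger than $\|f\|$.

Therefore, unless $\ti u$ becomes singular first, $\|W(t_3)\|=\sigma$ at some time $t_3\le C\sqrt PD<PD$. By \eqref{eq:cone2} and $\|W(t_2)\|\to0$, there is a uniform $t_4$ such that $\|W\|\le\sigma/2$ at time $\max(t_2,t_3-t_4)$. Since $|\p_tW|\le|\p_tu|+|\p_t\ti u|$, the Cauchy--Schwarz inequality gives
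\[
\frac{\sigma^2}{4t_4}\le2\int_D^{t_3}\|\p_t\ti u\|^2dt+2\int_D^{t_3}\|\p_tu\|^2dt .
\]
Both integrals are invariant under the rescaling, and the last one tends to zero. Thus (a) holds with $c_*:=\sigma^2/(16t_4)$.

\textbf{Step 4: an earlier singularity.} Suppose that $\ti u$ becomes singular before $\|W\|$ reaches $\sigma$. Since $\na W$ stays bounded, this can happen only in the boundary case. In the original variables we then have $T_+(g_n)\in I_n$, and $\ti u$ has no singular point in $B_{r_*}(x_*)$.

Let $0\le\phi\le1$ be a fixed smooth function which equals $1$ on $\p\Omega\setminus B_{r_*}(x_*)$ and vanishes at $x_*$ and on $S\cap\Omega$. We choose its support so close to $\p\Omega$ that $\int\phi\,\bfe(u(T))\le\eps_0/2$. The one-sided form of \eqref{eq:local}, applied to $\ti u$, gives
\[
\fm_\p(g_n)\le\int\phi\,\bfe(u(t_n))+o(1)\le\fm_\p(g)-\fm(x_*)+\eps_0/2+o(1).
\]
As $\fm(x_*)\ge\eps_0$, alternative (b) holds.
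\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\bar g\in\cG$ and $0\le t_0<T_+(\bar g)$, and let $\cG':=\{g\in\cG:g=\bar g\text{ for }t\le t_0\}$. This is a closed subset of $\cG$, on which $T_+>t_0$, and it equals $\cG$ if $t_0=0$. The set $\{T_+>T_1\}$ is open by lower semicontinuity. By Baire's theorem, both assertions follow once we show that it is dense in $\cG'$ for each $T_1$.

Suppose not. Then $T_+\le T_1$ on a non-empty open set $\mathcal U\subset\cG'$. After shrinking $\mathcal U$, Lemma~\ref{lem:energy} holds with the same $\bar E$ for all $g\in\mathcal U$. Hence $\cD$ and $\fm_\p$ take values in $[0,\bar E]$ on $\mathcal U$, and Proposition~\ref{prop:drop} holds there with a single constant $c_*$. Consider the bounded function
\[
\mathcal F:=\cD-\frac{c_*}{2\bar E}\,\fm_\p\qquad\text{on }\mathcal U .
\]
Let $g\in\mathcal U$, and let $g_n$ be given by Proposition~\ref{prop:drop}. For large $n$ we have $t_n>t_0$, so $g_n\in\mathcal U$. In case (a), $\mathcal F(g_n)\ge\mathcal F(g)+c_*/2$. In case (b), $\mathcal F(g_n)\ge\mathcal F(g)+c_*\eps_0/(6\bar E)-o(1)$. So from every point of $\mathcal U$ we can increase $\mathcal F$ by a fixed positive amount without leaving $\mathcal U$. This contradicts the boundedness of $\mathcal F$.
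\end{proof}

\end{document}
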